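\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Hi}{{\mathbb H}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tw}{\widetilde w}

\begin{document}
\title{The isodiametric problem in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 28A78, 49Q15, 52A40}

\begin{abstract}
We solve the isodiametric problem for the Carnot-Carath\'eodory distance in every Heisenberg group. Among all sets of given diameter, the Euclidean convex hull of a metric ball has the largest volume, and the other maximizers are obtained from it by vertically displacing its flat part. This gives the exact ratio between Hausdorff and Lebesgue measure. For the Kor\'anyi distance, the maximizers of unit diameter are the left translates of a Euclidean ball.
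\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article is about the volume that a subset of the Heisenberg group can have, once its diameter is prescribed. Let $\Hi^n$ be $\CC^n\times\RR$ with the Heisenberg product, let $d$ be its Carnot-Carath\'eodory distance, and let $|A|$ be the Lebesgue measure of $A\subset\Hi^n$. The definitions are recalled in Section \ref{secprel}. A set is {\bf isodiametric} if it has the largest measure among the sets with the same diameter.

In Euclidean space the isodiametric sets are the balls. This is why Hausdorff measure, normalized by the volume of a ball, equals Lebesgue measure. Rigot \cite{Ri} showed that the metric balls of $\Hi^n$ are not isodiametric. We determine the sets which are.

\begin{theorem}\label{Tmain}
Let $n\ge1$ and let $A_0$ be the Euclidean convex hull of the closed metric ball of radius $1/2$ centered at the origin of $\Hi^n$. Then $\diam A_0=1$, and every bounded measurable set $A\subset\Hi^n$ satisfies
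\begin{equation}\label{eqmain}
|A|\le\kappa_n(\diam A)^{2n+2},
\end{equation}
where
$$
\kappa_n=|A_0|=\frac{\pi^n}{n!}\int_0^\pi\left(\frac{\sin(\phi/2)}{\phi}\right)^{2n}
\frac{d}{d\phi}\left(\frac{\phi-\sin\phi}{\phi^2}\right)d\phi .
$$
If $\diam A=1$ and equality holds, then, up to a left translation and a null set,
\begin{equation}\label{eqextr}
A=\{(z,t+\varphi(z)):\ (z,t)\in A_0\},
\end{equation}
where $\varphi$ is a Lipschitz function vanishing for $|z|\ge1/\pi$.
\end{theorem}

The metric ball has a dent at each pole, and $A_0$ is obtained by filling the two dents. Thus $A_0$ has a {\bf flat part}, which lies over the disc $|z|\le1/\pi$.

The closest earlier work is that of Leonardi, Rigot and Vittone \cite{LRV}. They proved a regularity theorem for isodiametric sets, and they solved the problem among rotationally invariant sets, where they found $A_0$. They also discovered that the diameter is unchanged by suitable small displacements $\varphi\ne0$, so the lack of uniqueness in (\ref{eqextr}) is real. The problem without symmetry was left open there and, as far as we know, has remained open even for $n=1$. For the related isoperimetric problem, whose solutions have a different shape, see the recent preprints \cite{CKL1}, \cite{CKL2}. We do not use their results.

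There are two difficulties. The first is that $\Hi^n$ has no reflections in hyperplanes, on which the Euclidean symmetrization is based. The second is a lack of convexity. Arcozzi and Ferrari \cite{AF} computed the horizontal Hessian of the distance from a point in terms of the mean and imaginary curvatures of the metric sphere, and noted that this distance is not convex. We use their parametrization of the sphere, whose parameter $\phi$ is proportional to the imaginary curvature. The sphere is an envelope of paraboloids, one for each $\phi$, so that $d\le1$ becomes a family of quadratic inequalities.

In the symmetric case, as in \cite{LRV}, one compares the top of $A$ over $z$ with the bottom of $A$ over $-e^{i\phi}z$, for an angle $\phi$ depending on $|z|$. We transplant this pairing to an arbitrary set. We construct a harmonic gradient map from a Euclidean ball {\it into} the convex hull of the projection of $A$, which covers the hull with a sharp bound on the Jacobian. The quadratic inequalities are then diagonalized by spherical harmonics. Individually they do not favor symmetry, but their integral in $\phi$ does, apart from one mode which is controlled by the diameter. Finally, since the metric ball is not convex, passing to the convex hull causes a loss for $\pi/2<\phi<2\pi/3$. The mean value property shows that this loss forces a gain for smaller $\phi$.

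The covering step uses the contact set argument of Cabr\'e's proof of the isoperimetric inequality \cite{Ca}. Its boundary condition is a weak form of the second boundary condition, for which see \cite{Ur}. The extension to the convex hull uses the $c$-transform of optimal transport \cite{Vi}.

The paper is arranged as follows. Section \ref{secprel} contains the notation and the description of the metric ball. Theorem \ref{Tmain} is proved in Section \ref{secvol}, with the help of three elementary lemmas which are proved, independently, in Section \ref{seccalc}. In Section \ref{secex} we compute the Hausdorff measure of $\Hi^n$ and solve the same problem for the Kor\'anyi distance.

{\bf Note on the proofs.} A set and its closure have the same diameter, and (\ref{eqmain}) is invariant under dilations. We therefore consider only compact sets of diameter at most $1$. The decimal numbers in the proofs are bounds for values of elementary functions at specified points. No numerical integration is involved.

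\section{Notation and preliminaries}\label{secprel}

We identify $\CC^n$ with $\RR^{2n}$, denote the real scalar product by $\langle\cdot,\cdot\rangle$, and set $\omega(z,z')=\langle iz,z'\rangle$. The product of $\Hi^n$ is
$$
(z,t)\cdot(z',t')=(z+z',\,t+t'-2\omega(z,z')).
$$
The {\bf Carnot-Carath\'eodory distance} $d$ is the sub-Riemannian distance for which the fields $X_k=\partial_{x_k}+2y_k\partial_t$ and $Y_k=\partial_{y_k}-2x_k\partial_t$ are orthonormal. It is left invariant, and homogeneous under the dilations $(z,t)\mapsto(rz,r^2t)$. The closed unit ball is $\{|z|\le1,\ |t|\le g(|z|^2)\}$, where
\begin{equation}\label{eqball}
g\left(\frac{\sin^2\phi}{\phi^2}\right)=\frac{\phi-\sin\phi\cos\phi}{\phi^2},\qquad 0\le\phi\le\pi .
\end{equation}
See \cite[Section 5.2]{AF}, with $u=2\phi$, and \cite{LRV} for general $n$. For $0<\phi<\pi$ we set
\begin{equation}\label{eqcost}
\begin{split}
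c_\phi(z,z')&=\frac1\phi-\cot\phi\,|z-z'|^2+2\omega(z,z')\\
&=\frac1\phi-\cot\frac\phi2\,(|z|^2+|z'|^2)+\frac{|e^{i\phi}z+z'|^2}{\sin\phi}.
\end{split}
\end{equation}
Throughout the paper, $\tau=\pi-\phi$.

\begin{lemma}\label{Ldiam}
A set $A$ has diameter at most $1$ if and only if $t-t'\le c_\phi(z,z')$ for all $(z,t),(z',t')\in A$ and all $\phi\in(0,\pi)$.
\end{lemma}
\begin{proof}
The derivative of $1/\phi-s\cot\phi$ has the sign of $s-\sin^2\phi/\phi^2$. Hence its infimum over $\phi$ is $g(s)$ if $0\le s\le1$, and $-\infty$ if $s>1$. Now use $(z',t')^{-1}\cdot(z,t)=(z-z',t-t'-2\omega(z,z'))$, for both orders of the two points.
\end{proof}

Define
$$
\rho(\phi)=\frac{\sin(\phi/2)}{\phi/2},\qquad
\ell(\rho)=\inf_{0<\phi<\pi}\left(\frac1\phi-\frac{\rho^2}2\cot\frac\phi2\right)\quad(0\le\rho\le1).
$$
The function $\rho(\phi)$ decreases from $1$ to $2/\pi$. We have $\ell=1/\pi$ on $[0,2/\pi]$. For $\rho=\rho(\phi)$ the infimum is attained at $\phi$, and
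\begin{equation}\label{eqell}
\ell(\rho)=\frac{\phi-\sin\phi}{\phi^2}=\frac12g(\rho^2),\qquad \ell'(\rho)=-\rho\cot\frac\phi2 .
\end{equation}
Since $\ell$ is concave and nonincreasing, comparison with (\ref{eqball}) gives
$$
A_0=\{(z,t):\ 2|z|\le1,\ 2|t|\le\ell(2|z|)\}.
$$
Lemma \ref{Ldiam} and the second line of (\ref{eqcost}) show that $\diam A_0=1$. Let $V_n$ be the volume of the ball of radius $1/2$ in $\RR^{2n}$. Then $|A_0|=V_n\ell_n$, where
\begin{equation}\label{eqelln}
\ell_n=\int_0^1\ell(\rho)\,d(\rho^{2n})=\int_0^\pi\rho^{2n}\lambda\,d\phi,\qquad
\lambda(\phi)=\frac{d}{d\phi}\ell(\rho(\phi))=\rho|\rho'|\cot\frac\phi2 .
\end{equation}
This is the formula for $\kappa_n$.

It is sometimes better to index $c_\phi$ by its {\bf slope} $b=-\cot\phi=\cot\tau$. Then $c_\phi=G(b)+e_b$, with
$$
G(b)=\frac1{\pi/2+\arctan b},\qquad e_b(z,z')=b|z-z'|^2+2\omega(z,z').
$$

\begin{lemma}\label{Lthree}
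Let $u=|z-z'|$ and $v=|z'-z''|$. Then
\begin{equation}\label{eqthree}
e_{b_1}(z,z')+e_{b_2}(z',z'')-e_b(z,z'')\ge(b_1-b)u^2+(b_2-b)v^2-2\sqrt{1+b^2}\,uv .
\end{equation}
The right hand side is nonnegative if $b_1=\cot\tau_1$, $b_2=\cot\tau_2$ and $b=\cot(\tau_1+\tau_2)$, with $\tau_1,\tau_2>0$ and $\tau_1+\tau_2<\pi$.
\end{lemma}
\begin{proof}
With $a=z-z'$ and $a'=z'-z''$, the left hand side equals
$$
(b_1-b)u^2+(b_2-b)v^2-2b\langle a,a'\rangle+2\omega(a,a'),
$$
and $\langle a,a'\rangle^2+\omega(a,a')^2\le u^2v^2$. In the last assertion, $b_1-b$ and $b_2-b$ are positive and their product is $1+b^2$.
\end{proof}

We denote by $\BB$ the open Euclidean unit ball of $\RR^{2n}$, by $\Ss$ its boundary, and by $M_\rho$ the mean value over the sphere $\rho\Ss$.

\section{The volume of a set of given diameter}\label{secvol}

Let $A$ be compact, with $\diam A\le1$. Let $D$ be its projection on $\CC^n$ and let $W$ be the convex hull of $D$. The Euclidean diameter of $W$ is at most $1$. For $z\in D$, let $f^+(z)$ and $f^-(z)$ be the largest and the smallest $t$ with $(z,t)\in A$. The functions $f^+$ and $-f^-$ are upper semicontinuous, and
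\begin{equation}\label{eqconstr}
f^+(z)-f^-(z')\le c_\phi(z,z')\qquad(z,z'\in D,\ 0<\phi<\pi).
\end{equation}
The {\bf thickness} of $A$ is the function $w$ equal to $f^+-f^-$ on $D$ and to $0$ elsewhere. We have $0\le w\le1/\pi$ and $|A|\le\int w$. Thus Theorem \ref{Tmain} follows from its analytic version.

\begin{theorem}\label{Tw}
We have $\int w\le V_n\ell_n$. If equality holds then, after a left translation, $D=\{|z|\le1/2\}$ and $f^\pm(z)=\varphi(z)\pm\frac12\ell(2|z|)$ for $|z|<1/2$, with $\varphi$ as in Theorem \ref{Tmain}.
\end{theorem}

We may assume that $\int w\ge V_n\ell_n$, so that $W$ has nonempty interior. Let $h(\eta)=\max_{z\in W}\langle z,\eta\rangle$. Since $h(\xi)+h(-\xi)\le1$ on $\Ss$, we have $M_1h\le1/2$. The proof needs three lemmas.

\begin{lemma}\label{Lcover}
There are $R\in(0,1/2]$ and a Lipschitz function $\Psi$ on $\overline\BB$, with $\Delta\Psi=2nR$ in $\BB$, such that $T=\nabla\Psi$ maps $\BB$ into $W$ and
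\begin{equation}\label{eqcover}
\int_WF(z)\,dz\le R^{2n}\int_\BB F(T(y))\,dy
\end{equation}
for every Borel function $F\ge0$.
\end{lemma}
\begin{proof}
Let $L$ be the Lipschitz constant of $h$, and let $\mathcal C$ be the compact convex subset of $C(\Ss)$ formed by the $L$-Lipschitz functions with mean zero. For $u\in\mathcal C$ and $R\in\RR$, let $\Psi_{u,R}$ be the harmonic extension of $u$ minus $\frac R2(1-|y|^2)$. Fix $0<\epsilon<1/2$ and consider
$$
\xi\mapsto\min_{|y|\le1-\epsilon}\{\Psi_{u,R}(y)+h(\xi-y)\},\qquad \xi\in\Ss .
$$
This function is $L$-Lipschitz, depends continuously on $(u,R)$, and decreases in $R$ at a rate at least $\epsilon/2$. So it has mean zero for exactly one $R=R(u)$, and we obtain a continuous map of $\mathcal C$ into itself. Schauder's theorem gives $R_\epsilon$ and $\Psi_\epsilon$, with $\Delta\Psi_\epsilon=2nR_\epsilon$, such that
\begin{equation}\label{eqfix}
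\Psi_\epsilon(\xi)=\min_{|y|\le1-\epsilon}\{\Psi_\epsilon(y)+h(\xi-y)\},\qquad\xi\in\Ss .
\end{equation}

If $z$ is interior to $W$, then $h(\eta)>\langle z,\eta\rangle$ for $\eta\ne0$. By (\ref{eqfix}), $\Psi_\epsilon-\langle z,\cdot\rangle$ attains its minimum inside $\BB$. At the minimum point $\nabla\Psi_\epsilon=z$ and $D^2\Psi_\epsilon\ge0$. Hence $R_\epsilon\ge0$, and $0\le\det D^2\Psi_\epsilon\le R_\epsilon^{2n}$ there. The area formula gives (\ref{eqcover}) for $R_\epsilon$ and $\nabla\Psi_\epsilon$.

Taking $y=(1-\epsilon)\xi$ in (\ref{eqfix}) and averaging, we get $(1-\epsilon/2)R_\epsilon\le M_1h\le1/2$. Along a sequence $\epsilon\to0$, therefore, $R_\epsilon\to R\le1/2$ and $\Psi_\epsilon\to\Psi$, uniformly on $\overline\BB$ and locally smoothly in $\BB$. Inequality (\ref{eqcover}) passes to the limit for bounded continuous $F\ge0$. It then holds for all Borel $F\ge0$, and it implies $R>0$.

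It remains to show that $\Psi(y)-\Psi(y')\le h(y-y')$. Let $m_\epsilon$ be the maximum of $\Psi_\epsilon(y)-\Psi_\epsilon(y')-h(y-y')$ on $\overline\BB\times\overline\BB$, and suppose $m_\epsilon>0$. By (\ref{eqfix}) and the subadditivity of $h$, some maximizing pair has $y'\in\BB$. If also $y\in\BB$, let $\eta=y-y'\ne0$. The harmonic function $\Psi_\epsilon(\cdot+\eta)-\Psi_\epsilon$ has an interior maximum in $\BB\cap(\BB-\eta)$, so it is constant. We can then move the pair to $y=\eta/|\eta|$, $y'=y-\eta$. Thus some maximizing pair has $y\in\Ss$, and (\ref{eqfix}) gives
$$
m_\epsilon\le\Psi_\epsilon((1-\epsilon)y')-\Psi_\epsilon(y')+L\epsilon .
$$
This tends to $0$ by uniform convergence.
\end{proof}

Set $\mu=4R^2\le1$. By (\ref{eqcover}),
\begin{equation}\label{eqstart}
\ell_n\le\frac1{V_n}\int w\le\mu^n\int_0^1M_\rho(w\circ T)\,d(\rho^{2n}).
\end{equation}
Since $w\le1/\pi$, Lemma \ref{Lint}(i) gives $\mu\ge0.84$.

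We expand $\Psi=\Psi(0)+\frac R2|y|^2+\sum\psi_{m,j}$. Here $\psi_{m,j}$ is a real harmonic polynomial, homogeneous of degree $m\ge1$, whose monomials $y^\alpha\bar y^\beta$ satisfy $|\alpha|-|\beta|=\pm j$. Thus $0\le j\le m$ and $m-j$ is even. Let $a_{m,j}=M_1|\nabla\psi_{m,j}|^2$. These numbers are summable, because $T$ is bounded.

For $\rho=\rho(\phi)$, $0<\phi<\pi$, let $C(\rho)$ be the mean of $c_\phi(T(y),T(-e^{i\phi}y))$ over $|y|=\rho$. For $\rho\le2/\pi$, let $C(\rho)=1/\pi$.

\begin{lemma}\label{Lmean}
We have
$$
\int_0^1C(\rho)\,d(\rho^{2n})\le\ell_n\left[1+n(1-\mu)+\frac{n(n+1)}3(1-\mu)^2\right].
$$
\end{lemma}
\begin{proof}
Let $\Psi_\tau(y)=\Psi(e^{-i\tau}y)$. Since $-e^{i\phi}=e^{-i\tau}$,
$$
|e^{i\phi}T(y)+T(-e^{i\phi}y)|=|\nabla\Psi(y)-\nabla\Psi_\tau(y)|.
$$
The fields $y$ and $\nabla\psi_{m,j}$ are mutually orthogonal on each sphere, and the rotation preserves the type $(m,j)$. Hence
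\begin{align*}
M_\rho|T|^2&=R^2\rho^2+\sum a_{m,j}\rho^{2m-2},\\
M_\rho|\nabla\Psi-\nabla\Psi_\tau|^2&=2\sum(1-\cos j\tau)a_{m,j}\rho^{2m-2}.
\end{align*}
By (\ref{eqcost}),
\begin{equation}\label{eqC}
C(\rho)=\ell(\rho)+(1-\mu)\frac{\rho^2}2\cot\frac\phi2-2\sum a_{m,j}\,\rho^{2m-2}\,\frac{\cos\phi+\cos j\tau}{\sin\phi}.
\end{equation}
We integrate and use (\ref{eqelln}):
\begin{equation}\label{eqCint}
\int_0^1C\,d(\rho^{2n})=\ell_n[1+n(1-\mu)]-4n\sum a_{m,j}\,I(j,2m+2n-3),
\end{equation}
where
\begin{equation}\label{eqI}
I(j,N)=\int_0^\pi(\cos\phi+\cos j\tau)K_N(\phi)\,d\phi,\qquad K_N=\frac{\rho^N|\rho'|}{\sin\phi}.
\end{equation}
Termwise integration is allowed because the integrands which occur are uniformly bounded: for $\phi\ge\pi/2$ they are $O(m\rho^m)$, with $\rho<0.91$.

By Lemma \ref{Lint}(iii), all the integrals in (\ref{eqCint}) are nonnegative, except possibly when $m=j=2$ and $n\le2$. In that case we use the diameter of $W$. For $\rho<1$, the function
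$$
\frac12-\frac12\langle T(\rho\xi)-T(-\rho\xi),\xi\rangle=\frac12-R\rho-\sum_{m\ \mathrm{even}}m\rho^{m-1}\psi_{m,j}(\xi)
$$
is nonnegative on $\Ss$ and has mean $1/2-R\rho$. Pairing it with $\psi=\psi_{2,2}$ and letting $\rho\to1$, we find
$$
2M_1\psi^2\le(1/2-R)\max_\Ss|\psi| .
$$
The polynomials of this type form a $U(n)$-invariant space of real dimension $n(n+1)$, so $\max_\Ss\psi^2\le n(n+1)M_1\psi^2$. Moreover, $a_{2,2}=4(n+1)M_1\psi^2$, and $1/2-R\le(1-\mu)/3.8$ because $\mu\ge0.84$. Therefore
$$
a_{2,2}\le n(n+1)^2(1-\mu)^2/3.8^2 .
$$
By Lemma \ref{Lint}(ii), and since $n(n+1)\le6$, the exceptional term contributes at most
$$
\frac{4n}5\,\ell_na_{2,2}\le\frac{24}{5\cdot3.8^2}\,n(n+1)\ell_n(1-\mu)^2\le\frac{n(n+1)}3\ell_n(1-\mu)^2 .
$$
\end{proof}

If $D$ were convex, (\ref{eqconstr}) would give $M_\rho(w\circ T)\le C(\rho)$, and the theorem would follow quickly. In general $T$ takes values outside $D$, and we must extend $f^\pm$.

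\begin{definition}
A {\bf $\phi$-extension} is a pair of bounded Borel functions $F^\pm$ on $W$, with $F^+$ continuous, such that $F^+\ge f^+$ and $F^-\le f^-$ on $D$, and
$$
F^+(z)-F^-(z')\le c_\phi(z,z')\qquad(z,z'\in W).
$$
Its thickness is $\tw=F^+-F^-$.
\end{definition}

Thus $\tw\ge w$ on $D$, while $\tw$ might be negative elsewhere. Since rotations preserve spherical means,
\begin{equation}\label{eqshell}
M_\rho(\tw\circ T)\le C(\rho),\qquad\rho=\rho(\phi).
\end{equation}

\begin{lemma}\label{Lext}
For each $\phi\in(0,\pi)$ there is a $\phi$-extension with the following property.
\begin{enumerate}
\item[(i)] If $\phi\le\pi/2$, then $\tw(T(y))\ge\frac\mu2(1-|y|^2)\cot\phi$ for $y\in\BB$.
\item[(ii)] If $\phi\ge2\pi/3$, then $\tw\ge0$ on $W$.
\item[(iii)] If $\pi/2<\phi<2\pi/3$ and $\tw(z_0)<0$, then there is an affine function $U$ such that $U\ge w$ on $W$ and $U(z_0)\le\tw(z_0)+0.021$.
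\end{enumerate}
\end{lemma}
\begin{proof}
Given a compact set $J$ of slopes, let $c^J=\min_{b\in J}(G(b)+e_b)$ and
$$
F^+(z)=\inf_{z'\in D}\{f^-(z')+c^J(z,z')\},\qquad F^-(z')=\max_{z\in W}\{F^+(z)-c^J(z,z')\}.
$$
These functions are continuous, and they form a $\phi$-extension whenever $-\cot\phi\in J$. Moreover, $F^+(z)=\min_{z'\in W}\{F^-(z')+c^J(z,z')\}$. Fix $z_0\in W$ and choose $p,q\in W$ with
$$
F^+(z_0)=F^-(p)+c^J(z_0,p),\qquad F^-(z_0)=F^+(q)-c^J(q,z_0).
$$
For $b_1,b_2\in J$, let
$$
Q_{b_1,b_2}(z)=G(b_1)+G(b_2)+e_{b_1}(q,z)+e_{b_2}(z,p)-F^+(q)+F^-(p).
$$
This is $(b_1+b_2)|z|^2$ plus an affine function, and $Q_{b_1,b_2}\ge\tw$ on $W$. In particular, $Q_{b_1,b_2}\ge w\ge0$ on $D$. By concavity,
\begin{equation}\label{eqconc}
Q_{b_1,b_2}\ge w\ge0\ \text{ on }W,\quad\text{if }b_1+b_2\le0 .
\end{equation}
From now on, $b_1,b_2$ are slopes for which $Q_{b_1,b_2}(z_0)=\tw(z_0)$. We also have
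\begin{equation}\label{eqpq}
F^+(q)-F^-(p)\le G(b)+e_b(q,p),\qquad b\in J .
\end{equation}

(i) Take $J=\{-\cot\phi\}$. The map $T$ is harmonic and $|DT|^2\ge2nR^2$. Hence
$$
Q_{b_1,b_2}(T(y))-2R^2(1-|y|^2)\cot\phi
$$
is superharmonic. By (\ref{eqconc}), its lower limit at $\Ss$ is nonnegative, so it is nonnegative in $\BB$. Apply this with $z_0=T(y)$.

(ii) Suppose first that $\pi/4\le\tau\le\pi/3$, and take $J=\{\pm\cot\tau\}$. By (\ref{eqconc}), only the case $b_1=b_2=\cot\tau$ needs attention. Let $\theta=1/(4\cos^2\tau)\in[1/2,1]$, so that $(1-2\theta)\cot\tau=\cot2\tau$. We average (\ref{eqpq}) for $b=\cot\tau$ and $b=-\cot\tau$, with weights $1-\theta$ and $\theta$. Lemma \ref{Lthree} then gives
$$
\tw(z_0)\ge\frac2\phi-\frac{1-\theta}\phi-\frac\theta\tau=\frac{\theta}{\phi\tau}\,(4\tau+2\tau\cos2\tau-\pi).
$$
The last factor is concave on $[\pi/4,\pi/3]$ and vanishes at both endpoints. So $\tw(z_0)\ge0$.

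Suppose now that $\tau<\pi/4$, and take $J=[-1,0]$. By (\ref{eqconc}), $F^+\ge F^-$ on $W$. For $k=2,3$ and any points $z_0,\dots,z_k$, Lemma \ref{Lthree} gives
$$
\sum_{i=1}^kc_\phi(z_{i-1},z_i)\ge\frac k\phi+e_{\cot k\tau}(z_0,z_k)\ge c^J(z_0,z_k).
$$
For the last inequality, if $k\tau\le\pi/2$ we use the slope $0$ and $k/\phi\ge2/\pi$. Otherwise we use the slope $\cot k\tau$ and $k/\phi\ge1/(\pi-k\tau)$, which is equivalent to $(k+1)\tau\le\pi$.

Every integer $k\ge2$ is a sum of twos and threes. Splitting a chain accordingly, and using $F^+\ge F^-$ at the division points, we obtain
$$
f^+(z_0)-f^-(z_k)\le\sum_{i=1}^kc_\phi(z_{i-1},z_i)
$$
for every chain in $W$ with endpoints in $D$. For $k=1$ this is (\ref{eqconstr}). Let $F(z)$ be the infimum of $\sum c_\phi(z_{i-1},z_i)+f^-(z_k)$ over the chains in $W$ with $k\ge1$, $z_0=z$ and $z_k\in D$. Then $F\ge f^+$ on $D$ and $F(z)\le c_\phi(z,z')+F(z')$, so $F$ is finite. It is an infimum of uniformly Lipschitz functions, hence continuous. The required extension has upper function $F$, and lower function equal to $f^-$ on $D$ and to $F$ on $W\setminus D$.

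(iii) Take $J=[-1/\sqrt3,1/\sqrt3]$ and write $b_1=\sigma+\beta$, $b_2=\sigma-\beta$. Since $\tw(z_0)<0$, (\ref{eqconc}) gives $\sigma>0$. Also $\sigma+|\beta|\le1/\sqrt3$. The function $U=Q_{\beta,-\beta}$ is affine, and $U\ge w$ on $W$ by (\ref{eqconc}).

Let $s=|q-z_0|^2+|z_0-p|^2$, and let $H$, $\chi$, $s_*$ be as in Lemma \ref{Lkey}. Then
\begin{equation}\label{eqU}
U(z_0)-\tw(z_0)=H(0)-H(\sigma)-\sigma s .
\end{equation}
We use (\ref{eqpq}) and (\ref{eqthree}) with $b=-1/5$. Since $(u^2-v^2)^2+(2uv)^2=s^2$, the Cauchy-Schwarz inequality gives
$$
0>\tw(z_0)\ge H(\sigma)-G(-1/5)-(\chi-\sigma)s .
$$
The right hand side decreases in $s$, because $\chi>0.8>\sigma$. By Lemma \ref{Lkey}, it is nonnegative at $s=s_*$. Hence $s>s_*$, and Lemma \ref{Lkey} bounds (\ref{eqU}) by $0.021$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tw}]
For $|y|=\rho=\rho(\phi)$ with $\phi\le\pi/2$, let
$$
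\gamma(\rho)=\frac\mu2(1-\rho^2)\cot\phi,\qquad E(y)=\big(\gamma(\rho)-w(T(y))\big)_+ .
$$
By (\ref{eqshell}), Lemma \ref{Lext} and the bound $w\le1/\pi$,
\begin{equation}\label{eqcases}
M_\rho(w\circ T)\le
\begin{cases}
C(\rho)-M_\rho E&\text{if }\rho\ge\rho(\pi/2),\\
C(\rho)+M_\rho(\tw_-\circ T)&\text{if }\rho(2\pi/3)<\rho<\rho(\pi/2),\\
C(\rho)&\text{if }\rho\le\rho(2\pi/3),
\end{cases}
\end{equation}
where $\tw_-=\max\{-\tw,0\}$. We show that the gain in the first line pays for the loss in the second. Let $S$ be the number in Lemma \ref{Lwin}, and let $\Gamma$ be the average of $M_\rho E$ with respect to $d(\rho^2)$ over $1-S<\rho^2<1$. Note that $1-S>\rho(\pi/2)^2=8/\pi^2$.

Let $|y_0|$ be in the middle range, with $\tw(T(y_0))<0$, and let $U$ be given by Lemma \ref{Lext}(iii). We have $E\ge\gamma-U\circ T$, and $U\circ T$ is harmonic. So, for $\rho^2>1-S$, the Poisson integral of $E|_{\rho\Ss}$ at $y_0$ is at least
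$$
\gamma(\rho)-U(T(y_0))\ge\gamma(\rho)-0.021+\tw_-(T(y_0)).
$$
By Lemma \ref{Lwin}, the average of $\gamma$ over these $\rho$ is at least $0.0215\mu$. Moreover,
$$
0.021-0.0215\mu\le\tfrac14(1-\mu)^2 .
$$
Thus $\tw_-(T(y_0))$ is at most the average of these Poisson integrals plus $(1-\mu)^2/4$. The same is trivially true if $\tw(T(y_0))\ge0$. Taking the mean in $y_0$, we get
\begin{equation}\label{eqpay}
M_\rho(\tw_-\circ T)\le\Gamma+\tfrac14(1-\mu)^2,\qquad\rho(2\pi/3)<\rho<\rho(\pi/2).
\end{equation}

In the variable $\rho^2$, the middle range has length $5/(4\pi^2)<S$. Its measure for $d(\rho^{2n})$ is therefore strictly less than $\nu=n(8/\pi^2)^{n-1}S$. On the other hand, the integral of $M_\rho E$ over the outer range is at least $\nu\Gamma$. By Lemma \ref{Lint}(i),
$$
\nu/4\le0.032\,n\,(0.84)^{n-1}\le0.06\,n(n+1)\ell_n .
$$
Combining (\ref{eqstart}), (\ref{eqcases}), (\ref{eqpay}) and Lemma \ref{Lmean}, we conclude that
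$$
\frac1{V_n}\int w\le\ell_n\mu^n\left[1+n(1-\mu)+0.4\,n(n+1)(1-\mu)^2\right]\le\ell_n .
$$
The last step uses $\mu^{-n}\ge1+n(1-\mu)+\frac12n(n+1)(1-\mu)^2$. This proves the inequality. Equality forces $\mu=1$ and $\Gamma=0$.

Suppose that equality holds. The radial limits $T^*$ of $T$ belong to $W$, and $\langle T^*(\xi),\xi\rangle$ has mean $R=1/2\ge M_1h$. Hence $\langle T^*(\xi),\xi\rangle=h(\xi)$, and so $T^*=\nabla h$, a.e.\ on $\Ss$. Comparing normal and tangential components, we find that $\partial_\rho\Psi=h$ and that $\Psi-h$ is constant on $\Ss$. Thus $m\psi_{m,j}=\psi_{m,j}$, and only $m=1$ survives. After a left translation, $W=\{|z|\le1/2\}$, $T(y)=y/2$ and $C=\ell$.

By (\ref{eqcases}) and (\ref{eqpay}), $M_\rho(w\circ T)\le\ell(\rho)$ for all $\rho$, so equality holds for a.e.\ $\rho$. Fix such a radius $\rho=\rho(\phi)$. On the sphere $|z|=\rho/2$ we have $\tw\ge w$ a.e., by Lemma \ref{Lext} and (\ref{eqpay}). Then (\ref{eqshell}) shows that, a.e.\ on this sphere,
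$$
w=\tw,\qquad F^+(z)-F^-(-e^{i\phi}z)=c_\phi(z,-e^{i\phi}z)=\ell(\rho).
$$
At such points, (\ref{eqcost}) gives
\begin{equation}\label{eqrig}
F^+(z_1)-F^+(z)\le-\cot\frac\phi2\,(|z_1|^2-|z|^2)+\frac{|z_1-z|^2}{\sin\phi},\qquad z_1\in W .
\end{equation}
By continuity this holds on the whole sphere, and it forces $F^+$ to be constant there. Hence $w=\ell(\rho)$ a.e.\ on the sphere. Also $w=1/\pi$ a.e.\ for $|z|\le1/\pi$. Therefore $w(z)=\ell(2|z|)$ a.e.\ in $W$, and $D=W$.

We can now use $f^\pm$ themselves. For $1/\pi<|z|<1/2$, define $\phi$ by $\rho(\phi)=2|z|$. Then $f^+(z)-f^-(-e^{i\phi}z)\le\ell(2|z|)$, and integration shows that equality holds a.e. By semicontinuity, it holds everywhere. So $f^+$ satisfies (\ref{eqrig}) throughout the annulus. By (\ref{eqell}), the increments of $f^+(z)-\frac12\ell(2|z|)$ are locally $O(|z_1-z|^2)$, and this function is constant. After a vertical translation, $f^\pm=\pm\frac12\ell(2|z|)$ in the annulus.

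For $|z|\le1/\pi$, semicontinuity gives $w=1/\pi$ everywhere, so $f^\pm=\varphi\pm1/(2\pi)$. Since $A$ is closed, $\varphi=0$ for $|z|=1/\pi$. Finally,
$$
\varphi(z)-\varphi(z')\le g(|z-z'|^2)-g(0)+2\omega(z,z'),
$$
and by (\ref{eqball}) this is at most a constant times $|z-z'|$.
\end{proof}

\section{Calculations on the profile of the sphere}\label{seccalc}

In this section we prove the three lemmas which were quoted above. From $\rho(\phi)=\int_0^1\cos(t\phi/2)\,dt$ we see that $|\rho'|/\phi$ decreases on $(0,\pi)$. The function $\Theta(\phi)=1/\phi-\cot\phi$ is an odd power series with positive coefficients, and $|\rho'|/\rho=\frac12\Theta(\phi/2)$.

\begin{lemma}\label{Lint}
Let $\ell_n$ and $I(j,N)$ be as in (\ref{eqelln}) and (\ref{eqI}).
\begin{enumerate}
\item[(i)] $\pi\ell_n\ge(0.84)^n$.
\item[(ii)] $I(2,2n+1)\ge-\ell_n/5$.
\item[(iii)] $I(j,N)\ge0$ if $j\le1$, or $N\ge\max\{7,2j-1\}$, or $(j,N)=(3,5)$.
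\end{enumerate}
\end{lemma}
\begin{proof}
We use Chebyshev's inequality: the mean of a decreasing function increases when the weight is multiplied by a positive decreasing function.

(i) The probability density $\pi\lambda=2\pi(|\rho'|/\phi)\cos(\phi/2)$ is $\frac12\cos(\phi/2)$ times a decreasing function. Since $\rho^2\ge1-\phi^2/12$, we get
$$
\pi\ell_1\ge1-(\pi^2-8)/12>0.84 .
$$
Jensen's inequality gives $\pi\ell_n\ge(\pi\ell_1)^n$.

(ii) We have $I(2,2n+1)=\int_0^\pi(2\cos\phi-1)\rho^{2n}\lambda\,d\phi$. Since $\rho(\phi)=\cos(\phi/4)\rho(\phi/2)$, the weight $\rho^{2n}\lambda$ is $\cos(\phi/2)(1+\cos(\phi/2))$ times a decreasing function. The mean of $\cos\phi$ for this weight is thus at least $(2/3+\pi/4)/(2+\pi/2)>2/5$.

(iii) The integrand is positive for $j=0$ and vanishes for $j=1$. For $j\ge2$, integration by parts gives
\begin{equation}\label{eqparts}
I(j,N)=-\int_0^\pi P_jK_N'\,d\phi,\qquad P_j=\sin\tau-\frac{\sin j\tau}j .
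\end{equation}
The quotient $\sin j\tau/(j\sin\tau)$ is the mean of $\cos k\tau$ over $k=1-j,3-j,\dots,j-1$. Hence
$$
0\le P_j\le\tfrac16(j^2-1)\tau^2\sin\tau .
$$

Let $N\ge7$. We have
$$
(\log(\rho^N|\rho'|))'\le\frac1\phi-\frac72\Theta(\phi/2),\qquad
(\log K_N)'\le\Theta(\phi)-\frac72\Theta(\phi/2).
$$
The power series shows that $\Theta(\phi)/\Theta(\phi/2)$ increases. At $\phi=3\pi/4$ we have $\Theta(\phi)<1.43$ and $\frac72\Theta(\phi/2)>1.52$. So $K_N$ decreases on $(0,3\pi/4]$. For $\phi\ge3\pi/4$, the first logarithmic derivative is less than $-1$. Writing $K_*=K_N(3\pi/4)$, we have there
$$
K_N'\le(\cot\tau-1)K_N,\qquad K_N\sin\tau\le K_*/\sqrt2 .
$$
It follows that
$$
\int_{3\pi/4}^\pi P_jK_N'\,d\phi\le\frac{j^2-1}{6\sqrt2}K_*\int_0^{\pi/4}(\tau-\tau^2)\,d\tau\le0.018(j^2-1)K_* .
$$
On $[\pi/4,3\pi/4]$ we have $P_j\ge1/\sqrt2-1/j$. Moreover,
$$
\frac{K_N(\pi/4)}{K_*}=\left(3\tan\frac\pi8\right)^N\frac{\rho'(\pi/4)}{\rho'(3\pi/4)}\ge1.72\,(1.24)^{N-7}.
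$$
Therefore
$$
\frac{I(j,N)}{K_*}\ge\left(\frac1{\sqrt2}-\frac1j\right)\left(1.72\,(1.24)^{N-7}-1\right)-0.018(j^2-1).
$$
The right hand side increases with $N$. It is positive for $N=7$, $j=2,3,4$, and for $N=9$, $j=5$. For $j\ge5$, passing from $(j,N)$ to $(j+1,N+2)$ multiplies the first term by more than $3/2$, and the second by less than $3/2$. This covers $N\ge\max\{7,2j-1\}$.

Finally, $I(3,5)=\frac23\int_0^\pi\rho^6\cos2\phi\,d\phi$. On the whole line, $\rho^6$ is the Fourier transform of the sixfold convolution of the indicator of $[-1/2,1/2]$. This convolution equals $1/120$ at the point $2$. So
$$
\int_0^\infty\rho^6\cos2\phi\,d\phi=\pi/120>0.026 .
$$
On $[\pi,5\pi/4]$ we have $|\rho'|/\rho\ge1/\pi$, and this interval contributes at most
$$
(2/\pi)^6\int_0^{\pi/4}e^{-6s/\pi}\cos2s\,ds=(2/\pi)^6\,\frac{6/\pi+2e^{-3/2}}{36/\pi^2+4}<0.021 .
$$
The interval $[5\pi/4,7\pi/4]$ contributes a negative amount. The rest of the half line contributes at most $\int_{7\pi/4}^\infty(2/\phi)^6d\phi<0.003$. Hence $I(3,5)>0$.
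\end{proof}

\begin{lemma}\label{Lwin}
Let $s=1-\rho(\phi)^2$, and let $S$ be the value of $s$ at $\phi=1.27$. Then $0.1273<S<0.1274$ and
$$
\frac1S\int_0^Ss\cot\phi\,ds\ge0.043 .
$$
\end{lemma}
\begin{proof}
We have $s=1-2(1-\cos\phi)/\phi^2$, which gives the bounds for $S$. For $\phi\le1.27$,
$$
\frac s{\sin\phi}\ge\frac\phi{12}\left(1-\frac{\phi^2}{30}\right)\left(1+\frac{\phi^2}6+\frac{7\phi^4}{360}\right)\ge\frac\phi{12}\left(1+\frac{2\phi^2}{15}\right).
$$
Integrating by parts, we get
\begin{align*}
\int_0^Ss\cot\phi\,ds&=\frac{S^2}2\cot(1.27)+\frac12\int_0^{1.27}\frac{s^2}{\sin^2\phi}\,d\phi\\
&\ge0.00251+\frac1{288}\left(\frac{1.27^3}3+\frac{4\cdot1.27^5}{75}\right)>0.00549>0.043\,S .
\end{align*}
\end{proof}

\begin{lemma}\label{Lkey}
Let $\sigma>0$ and $\sigma+|\beta|\le1/\sqrt3$. Set $H(t)=G(t+\beta)+G(t-\beta)$ and
$$
\chi=\sqrt{1.04+\beta^2}-0.2,\qquad s_*=\frac{H(0)-G(-1/5)-0.021}\chi .
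$$
Then $H(0)-H(\sigma)-\sigma s_*\le0.021$.
\end{lemma}
\begin{proof}
We first estimate the linear term in $\sigma$. Let $\epsilon=\arctan|\beta|$ and $x=4\epsilon^2/\pi^2\le1/9$. Then $1-1.234x\le\cos\epsilon\le1-1.2x$. Let
$$
\Pi=\frac{\cos\epsilon}{1-x}=\prod_{k\ge1}\left(1-\frac x{(2k+1)^2}\right).
$$
Since $\sum_{k\ge1}(2k+1)^{-2}=\pi^2/8-1$, we have $1-0.234x\le\Pi\le e^{-0.233x}$. Hence
$$
-H'(0)=\frac8{\pi^2}(1+x)\Pi^2\le\frac8{\pi^2}(1+0.534x)\le0.811+0.44x .
$$
Also $G(-1/5)+0.021<0.7492$, and so
$$
s_*\ge\frac{\frac4\pi\Pi-0.7492\cos\epsilon}{\sqrt{1+0.04\cos^2\epsilon}-0.2\cos\epsilon}
\ge\frac{0.524+0.6x}{0.82+0.25x}\ge0.639+0.44x .
$$
Thus $-H'(0)-s_*\le0.172$.

For the remainder, with $b=-\cot\phi$ we have
$$
G''(b)=\frac{\Lambda(\phi)}{(1+b^2)^2},\qquad\Lambda(\phi)=\frac{2\Theta(\phi)}{\phi^2}.
$$
The function $\Lambda$ is convex, by the power series of $\Theta$. Moreover, $\Lambda(2)>0.478$ and $0<\Lambda'(2)<0.001$. So $\Lambda\ge0.477$ on $[\pi/3,2\pi/3]$. Jensen's inequality for $q\mapsto(1+q)^{-2}$ gives
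$$
\int_0^\sigma(\sigma-t)H''(t)\,dt\ge\frac{0.477\,\sigma^2}{(1+q)^2},\qquad
q=\beta^2+\frac{\sigma^2}6\le\left(\frac1{\sqrt3}-\sigma\right)^2+\frac{\sigma^2}6 .
$$
By Taylor's formula, it suffices to check that
$$
0.172\,\sigma-0.477\,\sigma^2(1+q)^{-2}\le0.021 .
$$
For $\sigma\le0.12$ this is clear. For $0.12\le\sigma\le0.185$ we have $q\le0.212$, and the left hand side is at most $0.172\sigma-0.32\sigma^2<0.0209$. For $\sigma\ge0.185$ we have $q\le0.16$, and it is at most $0.172\sigma-0.354\sigma^2<0.0209$.
\end{proof}

\section{Examples}\label{secex}

\subsection{The Hausdorff measure of the Heisenberg group}
Let $Q=2n+2$. Let $\mathcal H^Q$ be the Hausdorff measure of $(\Hi^n,d)$, defined with the sums $\sum(\diam E_i)^Q$. Let $\mathcal S^Q$ be the spherical measure, in which the $E_i$ are balls. The link between these measures and the isodiametric problem is discussed in \cite{Ri}. Theorem \ref{Tmain} makes it explicit.

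\begin{corollary}
For every Borel set $E\subset\Hi^n$,
$$
\mathcal H^Q(E)=\frac{|E|}{\kappa_n},\qquad \mathcal S^Q(E)=\frac{\kappa_n}{|B(0,1/2)|}\,\mathcal H^Q(E).
$$
\end{corollary}
\begin{proof}
By (\ref{eqmain}), $|E|\le\kappa_n\mathcal H^Q(E)$. The reverse inequality follows from Vitali's covering theorem, applied to the translates and dilates of $A_0$. The same argument with balls gives $|E|=|B(0,1/2)|\,\mathcal S^Q(E)$.
\end{proof}

\subsection{The Kor\'anyi distance}
Let $d_K$ be the left invariant distance associated with the gauge $(|z|^4+t^2)^{1/4}$. Its balls are convex, and the proof becomes much shorter.

\begin{theorem}\label{Tkor}
The Euclidean ball $A_K=\{|z|^2+t^2\le1/4\}$ has $d_K$-diameter $1$. Every measurable set $A$ of $d_K$-diameter at most $1$ satisfies $|A|\le|A_K|$. Equality holds only if $A$ is a left translate of $A_K$, up to a null set.
\end{theorem}
\begin{proof}
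The infimum of $(1-s\cos\phi)/\sin\phi$ over $0<\phi\le\pi/2$ is $\sqrt{1-s^2}$ for $0\le s\le1$, and $-\infty$ for $s>1$. So Lemma \ref{Ldiam} holds for $d_K$, provided that $\phi\le\pi/2$ and that $1/\phi$ is replaced by $1/\sin\phi$ in (\ref{eqcost}). The same change in the definition of $\ell$ gives
$$
\ell(\rho)=\sqrt{1-\rho^2},\qquad\rho(\phi)^2=1-\tan^2(\phi/2),
$$
where the second formula locates the infimum. Again $\ell'=-\rho\cot(\phi/2)$. The set corresponding to $A_0$ is $A_K$, and it has no flat part.

We define $\ell_n$, $C$ and $I(j,N)$ as before, with $\phi$ ranging in $(0,\pi/2)$. Formulae (\ref{eqC}) and (\ref{eqCint}) are unchanged, and now
$$
K_N=\tfrac14\rho^{N-1}(2-\rho^2)^2 .
$$
For $N\ge5$, this function decreases to $0$ as $\phi$ increases to $\pi/2$. Hence $I(j,N)\ge0$, by (\ref{eqparts}) if $j\ge2$ and trivially otherwise. The only remaining integral with $j\ge2$ is
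$$
I(2,3)=\int_0^1(1-3u^2)\,\frac{1-u^2}{1+u^2}\,du,\qquad u=\tan(\phi/2).
$$
It is positive, because both factors decrease and the first has mean zero.

The proof of Lemma \ref{Lext}(i) applies for every $\phi$, and it gives $M_\rho(w\circ T)\le C(\rho)$. By Lemma \ref{Lcover},
$$
|A|\le|A_K|\,\mu^n[1+n(1-\mu)]\le|A_K| .
$$
Equality forces $\mu=1$. The last part of the proof of Theorem \ref{Tw} then applies in $0<|z|<1/2$, and it gives $f^\pm=\pm\frac12\ell(2|z|)$ after a left translation.
\end{proof}

\end{document}
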